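\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,thmtools,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\declaretheorem[style=remark,qed=$\Diamond$]{remark}
\declaretheorem[style=remark,qed=$\Diamond$]{example}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\poly}{poly}
\newcommand{\Hilbert}{\mathcal{H}}
\newcommand{\Pset}{\mathcal{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{Strengthened Splitting for Simulating Coulomb Dynamics\\ at Polylogarithmic Cost in the Basis Size}
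\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a quantum computer can simulate $\eta$ electrons with Coulomb interactions in a basis of $N$ plane waves, for time $t$ and with error $\eps$, using a number of gates that is polylogarithmic in both $N$ and $1/\eps$. The best earlier bounds known to us grow like $N^{1/3}$. For a neutral system and $t\geq1$, the gate count is $\tO(\eta^5t)$ on arbitrary states. It drops to $\tO(\eta^3t)$ at bounded energy per particle when the nuclei are separated and have bounded charges. The method computes the resolvent of the sum of the kinetic and potential energies, and can be expressed through ``strengthenings'' of the two summands. We apply it to the molecular Schr\"odinger equation on the whole space, to extended systems and to eigenvalue estimation.
\end{abstract}

\section{Introduction}
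The motion of interacting particles is among the oldest proposed targets for a quantum computer \cite{Zalka,Kassal}. In \emph{first quantisation}, each of $\eta$ electrons is expanded in $N$ basis functions and the state occupies $O(\eta\log N)$ qubits. Refining the basis therefore costs very little memory. It has been much more expensive in running time, because both the kinetic energy and the Coulomb potential are unbounded. For plane waves in a box of side $L$, with resolution $h:=L/N^{1/3}$, their norms grow like $h^{-2}$ and $h^{-1}$, respectively. The kinetic energy is diagonal in this basis, and its norm can be removed from the cost by passing to the interaction picture \cite{LowWiebe}. The potential remains an obstacle even for the simplest atom.

\begin{example}[Hydrogen]\label{ex:hydrogen}
In the plane wave basis, the potential of a proton is a combination of momentum shifts by vectors $\nu\in\Z^3\setminus\{0\}$, with coefficients of modulus $1/(\pi L|\nu|^2)$. The sum of these moduli over the shifts that fit in the basis is of order $1/h$, and the cost of interaction picture simulation is proportional to this sum.

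On the other hand, the ground state in $\R^3$ is a multiple of $e^{-|x|}$, whose Fourier transform is a multiple of $(1+|k|^2)^{-2}$. Its component at frequencies above $1/h$ has norm of order $h^{5/2}$, so representing it with error $\eps$ requires $1/h$ to be at least of order $\eps^{-2/5}$. Any power of $1/h$ in the gate count thus becomes a power of $1/\eps$, however accurately the discretised problem is solved.
\end{example}

Much work has gone into lowering this power. Babbush, Berry, McClean and Neven \cite{BBMN} obtained the gate count $\tO(\eta^3t/h)$, which is $\tO(\eta^{8/3}N^{1/3}t)$ at fixed density. Su, Berry, Wiebe, Rubin and Babbush \cite{Su} compiled this algorithm, as well as a variant based on qubitisation. Berry et al.\ \cite{FMM} improved the dependence on $\eta$ by combining product formulas with the fast multipole method. For the continuum problem, Kivlichan et al.\ \cite{Kivlichan} and Childs et al.\ \cite{CLLLZ} replace $1/|x|$ by a bounded potential, and their costs grow with its supremum. Product formulas for the unregularised potential have been analysed by Burgarth et al.\ \cite{Burgarth}, Becker et al.\ \cite{Becker}, and Fang, Wu and Soffer \cite{FWS}. The resulting errors decay like a power of the number of steps. Restricting to low energies, as in Zlokapa and Somma \cite{ZS}, can replace the normalisation of a Hamiltonian by its square root, which is still a power of $1/h$.

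This leaves the question of whether Coulomb dynamics can be simulated with a number of gates that is polynomial in $\eta$, $t$, $\log N$ and $\log(1/\eps)$. To our knowledge it has remained open, and we answer it affirmatively. The following table compares the bounds for a neutral system and $t\geq1$. Polylogarithmic factors are omitted, as is a factor $(\eta Nt/\eps)^{o(1)}$ in the third row, which refers to a real-space grid at fixed density.
\begin{center}
\begin{tabular}{|l|l|l|}\hline
Method & Gates & States\\ \hline
Interaction picture \cite{BBMN,Su} & $\eta^3t/h$ & all\\
Qubitisation \cite{Su} & $(\eta^3/h+\eta^2/h^2)\,t$ & all\\
Fast multipole \cite{FMM} & $(\eta^{5/3}/h+\eta/h^2)\,t$ & fermionic\\
Theorem~\ref{th:main} & $\eta^5t$ & all\\
Corollary~\ref{cor:extended} (separated nuclei) & $\eta^3t$ & energy $O(\eta)$\\ \hline
\end{tabular}
\end{center}
The improvement in $N$ is exponential, but it is not an improvement in $\eta$. Up to the omitted factors, Theorem~\ref{th:main} beats the first three rows once $1/h\gg\eta^2$. Corollary~\ref{cor:extended} removes the factor $1/h$ from the first row, and beats the third once $1/h\gg\eta$. We do not optimise constants or logarithms, and preparation of the initial state is not counted in any row.

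Our method can be expressed in the framework of Arag\'on Artacho, Campoy and Tam \cite{ACT}, which builds on \cite{Combettes,DaoPhan}. They compute the resolvent of a sum by sharing the identity among the summands and applying a splitting method to the resulting \emph{strengthenings}. We sum a Neumann series, which coincides with a special case of their strengthened forward-backward method, in a norm defined by the strengthened kinetic energy. The potential then only occurs between two factors that damp transitions which fail to conserve energy. We implement this product as a single operator, so that the sum in Example~\ref{ex:hydrogen} never has to be paid for.

Several other ingredients have precedents. Tong, An, Wiebe and Lin \cite{TAWL} compute resolvents of $A+B$ on a quantum computer by preconditioning with $A$, and obtain functions of $A+B$ from contour integrals. Their cost depends on the normalisation of $B$, which is of order $1/h$ here. Deiml and Peterseim \cite{DP} implement a symmetrically preconditioned elliptic operator as a whole. The estimate behind Theorem~\ref{th:main} is a discrete relative of Kato's smoothing estimates \cite{Kato66}, used for many-body Born series by Iorio and O'Carroll \cite{IO}. What is needed here is a form of that estimate which a short circuit can realise.

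\bigskip

The paper is arranged as follows. Section~\ref{s:prelim} fixes the Hamiltonian and collects standard facts about circuits. Section~\ref{s:strength} treats strengthenings of linear operators and their implementation. Section~\ref{s:fb} contains the algorithm for arbitrary states, and Section~\ref{s:low} the faster one for low energies. Section~\ref{s:applications} gives three applications. An energy bound needed for two of them is proved in Appendix~\ref{s:appendix}.

\section{Preliminaries}\label{s:prelim}
All Hilbert spaces are complex and all operators are linear. We write $|x|$ and $|x|_\infty$ for the Euclidean and maximum norms, and set $\jb{x}:=\max\{1,|x|_\infty\}$. Unless stated otherwise, $C$ denotes an absolute constant whose value may change from line to line.

\subsection{Operators and Hamiltonians}
An operator $A$ is \emph{$\alpha$-monotone} if $\operatorname{Re}\langle x,Ax\rangle\geq\alpha\|x\|^2$ for all $x$, and \emph{monotone} if this holds with $\alpha=0$. Its \emph{resolvent} with parameter $\theta>0$ is $J_{\theta A}:=(\Id+\theta A)^{-1}$, whenever the inverse exists.

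We consider $\eta\geq1$ electrons and fixed nuclei at $R_1,\dots,R_M\in\R^3$ with positive integer charges $Z_1,\dots,Z_M$. Set
$$Z:=\sum_{l=1}^MZ_l\qquad\text{and}\qquad Q:=\eta+Z.$$
The system is \emph{neutral} if $Z=\eta$. On the torus of side $L\geq1$, the Coulomb kernel and the potential energy are, in atomic units,
$$v_L(x):=\frac1{\pi L}\sum_{\nu\in\Z^3\setminus\{0\}}\frac{e^{2\pi i\nu\cdot x/L}}{|\nu|^2},\qquad
\mathbf V_L:=\sum_{1\leq k<j\leq\eta}v_L(x_j-x_k)-\sum_{j,l}Z_l\,v_L(x_j-R_l).$$
The function $v_1(x)-1/|x|$ has constant Laplacian on ${]-1,1[}^3$ and is therefore smooth there. By scaling,
\begin{equation}\label{eq:ewald}
\bigl|v_L(x)-1/|x|\bigr|\leq C/L\quad\text{whenever }0<|x|_\infty\leq L/2.
\end{equation}
Combining \eqref{eq:ewald} with a cutoff to the ball of radius $1/2$ and Hardy's inequality $\|u/|x|\|\leq2\|\nabla u\|$ on $\R^3$ gives, for $u$ on the three-dimensional torus,
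\begin{equation}\label{eq:hardy}
\|v_Lu\|\leq C(\|u\|+\|\nabla u\|).
\end{equation}

Let $n$ be a power of two, $N:=(2n)^3$ and $\Pset:=\{-n,\dots,n-1\}^{3\eta}$. For $p=(p_1,\dots,p_\eta)\in\Pset$, with $p_j\in\Z^3$, let $\ket p$ be the normalised plane wave $L^{-3\eta/2}e^{2\pi ip\cdot x/L}$. These vectors span the state space $\Hilbert$ of $\eta\log_2N$ qubits. The \emph{plane wave Hamiltonian}
$$H=T+V$$
is the compression of $-\frac12\Delta+\mathbf V_L$ to $\Hilbert$, as in \cite{BBMN,Su}. We impose no permutation symmetry, so our results apply in particular to fermions. Spin registers are left untouched. The kinetic part is
$$T\ket p=E(p)\ket p,\qquad E(p):=\sum_{j=1}^\eta E_j(p),\qquad E_j(p):=\frac{2\pi^2}{L^2}|p_j|^2.$$

To describe $V$, call $\xi=(j,k,\nu)$ a \emph{move} if $1\leq j\leq\eta$, $0\leq k\leq\eta$, $\nu\in\Z^3$ and $|\nu|_\infty\leq10n$. The index $k=0$ stands for the nuclei. For $k<j$, let $p\oplus\xi$ be obtained from $p$ by adding $\nu$ to $p_j$ and, if $k\geq1$, subtracting $\nu$ from $p_k$. A pair $(p,\xi)$ with $p\in\Pset$ is \emph{admissible} if $k<j$, $\nu\neq0$ and $p\oplus\xi\in\Pset$. In that case $|\nu|_\infty<2n$, and $(p\oplus\xi,\bar\xi)$ is also admissible, where $\bar\xi:=(j,k,-\nu)$. We have
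\begin{equation}\label{eq:V}
V=\sum_{(p,\xi)\text{ admissible}}c_k(\nu)\ket{p\oplus\xi}\bra p,
\end{equation}
where
$$c_0(\nu):=-\frac1{\pi L|\nu|^2}\sum_{l=1}^MZ_le^{-2\pi i\nu\cdot R_l/L},\qquad c_k(\nu):=\frac1{\pi L|\nu|^2}\quad(k\geq1).$$
With $z_0:=Z$ and $z_k:=1$ for $k\geq1$, it holds that
\begin{equation}\label{eq:coeff}
|c_k(\nu)|=|c_k(-\nu)|\leq\frac{z_k}{L\jb\nu^2}\qquad\text{and}\qquad\sum_{k=0}^\eta z_k=Q.
\end{equation}

\subsection{Circuits and Encodings}
The numerical data are $\eta$, $Z$, $n$, $L$, the nuclear coordinates, the time $t$, the error $\eps$, and the parameters $\mu,\Lambda,S$ introduced later. We take them to be rational, each of bit length at most $\ell$, and write $\tO(g)$ for $g\poly(\ell)$. The hidden factor is thus polylogarithmic in $N$ and $1/\eps$. All auxiliary scalar parameters below are at most $2^{\poly(\ell)}$ in modulus, and step sizes and normalisations are at least $2^{-\poly(\ell)}$.

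Circuits consist of one- and two-qubit gates and may use ancillas initialised to $\ket0$. A circuit $U$ \emph{implements} a unitary $W$ \emph{with error $\eps$ on a subspace $\mathcal L$} if
$$\|U(\ket0\otimes\psi)-\ket0\otimes W\psi\|\leq\eps\|\psi\|\quad\forall\psi\in\mathcal L.$$
If no subspace is named, the whole space is meant. The \emph{block} of $U$ is the operator $\bra0U\ket0$, where the brackets refer to the ancillas.

\begin{definition}[Encoding]
An operator $X$ has a \emph{$(\kappa,g)$-encoding} if, for every $\delta\in{]0,\frac12]}$, there is a circuit $U$ with at most $g\poly(\ell,\log\frac1\delta)$ gates such that $\|X-\kappa\bra0U\ket0\|\leq\delta$.
\end{definition}

The \emph{normalisation} $\kappa$ can always be increased by rotating one extra ancilla.

\begin{definition}[Cheap functions and distributions]
A function of $\tO(\eta)$ bits is \emph{cheap} if it can be evaluated with absolute error $\delta$ by a Boolean circuit of size $Q\poly(\ell,\log\frac1\delta)$. A family of probability distributions $\rho(\cdot\,|\,p)$ on strings of $\poly(\ell)$ bits is \emph{cheap} if its nonzero values are at least $2^{-\poly(\ell)}$ and the probability of starting with a given prefix is a cheap function of $p$ and the prefix.
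\end{definition}

For instance, $E(p)$, $c_k(\nu)$ and the map $(p,\xi)\mapsto p\oplus\xi$ are cheap. Integers are stored in binary with an offset, so that prefixes correspond to intervals.

\begin{proposition}[Calculus of encodings]\label{prop:calculus}
Let $X$ have a $(\kappa,g)$-encoding and let $\delta\in{]0,\frac12]}$.
\begin{enumerate}[(i)]
\item\label{it:algebra} A product or convex combination of the blocks of $m$ circuits of size at most $s$ is the block of a circuit of size $O(m^2s)$. In particular, if $X'$ has a $(\kappa',g')$-encoding, then $XX'$ has a $(\kappa\kappa',g+g')$-encoding and $X+X'$ has a $(\kappa+\kappa',g+g')$-encoding.
\item\label{it:diag} A diagonal operator with cheap entries of modulus at most $1$ has a $(1,Q)$-encoding.
\item\label{it:sample} Let $\rho$ be cheap and let $W$ be the isometry $\ket p\mapsto\sum_\xi\sqrt{\rho(\xi\,|\,p)}\,\ket p\ket\xi$. If $X$ acts on both registers, then $W^*XW$ has a $(\kappa,g+Q)$-encoding.
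\item\label{it:amplify} If $\kappa\geq1$ and $\|X-W\|\leq\delta$ for a unitary $W$, then $W$ can be implemented with error $C\sqrt\delta$ using $\kappa g\poly(\ell,\log\frac1\delta)$ gates.
\item\label{it:invert} If $X=X^*$ and $\kappa\geq1$, there is a real polynomial $P$ with $|P(x)-1/x|\leq\delta$ on $[\frac12,\kappa]$ such that $P(X)$ has an $(8,\kappa g\log\frac\kappa\delta)$-encoding. Hence, if $X\geq\frac12\Id$, then $X^{-1}$ has an $(8,\kappa g)$-encoding.
\item\label{it:simulate} If $X=X^*$ and $s\geq0$, then $e^{-isX}$ can be implemented with error $\delta$ using at most $(1+\kappa s)g\poly(\ell,\log\frac1\delta)$ gates.
\end{enumerate}
\end{proposition}
\begin{proof}
For \eqref{it:algebra}, see \cite[Lemmas~52 and~53]{GSLW}. For \eqref{it:diag}, compute the entry reversibly, rotate an ancilla accordingly, and uncompute. Item \eqref{it:sample} follows from the bit-by-bit state preparation of \cite{Zalka,GR}. Items \eqref{it:amplify}, \eqref{it:invert} and \eqref{it:simulate} follow from Theorem~28, from Theorem~56 with Corollary~69, and from Corollary~62 of \cite{GSLW}, respectively. In \eqref{it:amplify} and \eqref{it:simulate} we also use that a circuit whose block is within $\delta$ of a unitary implements it with error $\sqrt{2\delta}$.
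\end{proof}

Our distributions will be assembled from one that gives equal weight to all dyadic scales.

\begin{example}[Dyadic distributions]\label{ex:dyadic}
For $d\in\{1,2,3\}$ and a positive integer $b=\poly(\ell)$, let $\lambda_d^b$ be the average, over $s=1,\dots,b$, of the uniform distributions on the cubes $\{x\in\Z^d:|x|_\infty<2^s\}$. The smallest of these cubes containing $x$ has at most $(4\jb x)^d$ points, so
\begin{equation}\label{eq:dyadic}
\lambda_d^b(x)\geq\frac1{b\,(4\jb x)^d}\quad\text{whenever }|x|_\infty<2^b.
\end{equation}
The mass of any box is a sum of $b$ explicit rational numbers. Consequently $\lambda_d^b$, its translates by cheap integer vectors, and averages of two such translates are all cheap.
\end{example}

From now on, $b:=\log_2(8n)$ and $\lambda_d:=\lambda_d^b$.

\section{Strengthenings of linear operators}\label{s:strength}
We now recall the notion of strengthening from \cite{ACT}, specialised to linear operators, and use it to describe encodings of resolvents.

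\begin{definition}[$(\theta,\sigma)$-strengthening \cite{ACT}]
For $\theta>0$ and $\sigma\in\R$, the \emph{$(\theta,\sigma)$-strengthening} of an operator $A$ is $A^{(\theta,\sigma)}:=\theta A+\sigma\Id$.
\end{definition}

If $A$ is $\alpha$-monotone, then $A^{(\theta,\sigma)}$ is $(\theta\alpha+\sigma)$-monotone. Moreover,
\begin{equation}\label{eq:share}
\Id+\theta\sum_iA_i=\sum_iA_i^{(\theta,\sigma_i)}\quad\text{whenever}\quad\sum_i\sigma_i=1.
\end{equation}
The resolvent of a sum can therefore be found by applying a splitting method to strengthenings of the summands. For two operators, take $\sigma_A+\sigma_B=1$ and step size $\gamma=1/\sigma_B$ in the strengthened forward-backward method of \cite[Theorem~2]{ACT}. The iteration for $J_{\theta(A+B)}q$ becomes
\begin{equation}\label{eq:fb}
x_{m+1}=J_{\theta A}(q-\theta Bx_m).
\end{equation}
For skew-adjoint $B$, the step size condition in that theorem forces $\theta\|B\|<1$. A change of norm gives a much weaker condition.

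\begin{theorem}[Forward-backward method in the strengthened norm]\label{th:fb}
Let $A$ and $B$ be operators on $\Hilbert$, with $A$ diagonal and monotone, and let $\theta>0$. Define
\begin{equation}\label{eq:DK}
D:=\bigl|A^{(\theta,1)}\bigr|^{-1/2},\qquad\Phi:=DA^{(\theta,1)}D,\qquad K:=\theta DBD.
\end{equation}
\begin{enumerate}[(i)]
\item\label{it:factor} $\Phi$ is unitary, $\|D\|\leq1$, and $J_{\theta(A+B)}=D(\Phi+K)^{-1}D$ whenever $\Phi+K$ is invertible.
\item\label{it:linear} If $\|K\|\leq\frac12$, then $x:=J_{\theta(A+B)}q$ exists and the iterates \eqref{eq:fb} satisfy
$$\|D^{-1}(x_m-x)\|\leq2^{-m}\|D^{-1}(x_0-x)\|.$$
\item\label{it:encode} If $\Phi$ has cheap entries and $K$ has a $(\frac12,Q)$-encoding, then $(\Phi+K)^{-1}$ has a $(2,Q)$-encoding.
\end{enumerate}
\end{theorem}
\begin{proof}
\eqref{it:factor}:~The diagonal entries of $A^{(\theta,1)}$ have real part at least $1$, and those of $\Phi$ are their phases. The formula follows from $D(\Id+\theta(A+B))D=\Phi+K$.

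\eqref{it:linear}:~Since $J_{\theta A}=D\Phi^*D$, the variables $y_m:=D^{-1}x_m$ satisfy $y_{m+1}=\Phi^*(Dq-Ky_m)$. This is a $\frac12$-contraction whose fixed point is $(\Phi+K)^{-1}Dq=D^{-1}x$.

\eqref{it:encode}:~Starting from $y_0=0$ gives $y_m=X_mDq$, where
$$X_m:=\sum_{s=0}^{m-1}(-\Phi^*K)^s\Phi^*\qquad\text{and}\qquad\|X_m-(\Phi+K)^{-1}\|\leq2^{1-m}.$$
By Proposition~\ref{prop:calculus}\eqref{it:algebra} and \eqref{it:diag}, the term of index $s$ is encoded with normalisation $2^{-s}$, and so $X_m$ is encoded with normalisation $2$. For error $\delta$, take $m=O(\log\frac1\delta)$ and encode each factor with error $\delta/(Cm)$. This uses $Q\poly(\ell,\log\frac1\delta)$ gates.
\end{proof}

Encoding $K$ as a product of three factors would bring back the normalisation of $B$. The next lemma avoids this. It is a version of the quantum walk construction of Childs \cite{Childs}, and can be read as a circuit form of the weighted Schur test.

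\begin{lemma}[Encoding a weighted potential]\label{l:schur}
Let $f\colon\Pset\to{]0,1]}$ be cheap, let $D\ket p=\sqrt{f(p)}\,\ket p$, and let $\theta,\kappa>0$. Suppose that $\rho$ is a cheap family of distributions on moves such that, for every admissible $(p,\xi)$ with $\xi=(j,k,\nu)$ and $p':=p\oplus\xi$,
\begin{equation}\label{eq:schur}
\theta^2|c_k(\nu)|^2f(p)f(p')\leq\kappa^2\rho(\xi\,|\,p)\,\rho(\bar\xi\,|\,p').
\end{equation}
Then $\theta DVD$ has a $(\kappa,Q)$-encoding.
\end{lemma}
\begin{proof}
Let $\Sigma$ map $\ket p\ket\xi$ to $\ket{p'}\ket{\bar\xi}$ for admissible pairs and fix all other basis vectors. This is a cheap involution, so it is performed in place by a reversible circuit of size $\tO(Q)$. Let $\Gamma$ be diagonal, with entry
$$\Gamma(p,\xi):=\frac{\theta c_k(\nu)\sqrt{f(p)f(p')}}{\kappa\sqrt{\rho(\xi\,|\,p)\rho(\bar\xi\,|\,p')}}$$
at admissible pairs with nonzero denominator, and $0$ elsewhere. These entries are cheap. By \eqref{eq:schur}, they have modulus at most $1$, and the numerator vanishes whenever the denominator does. With $W$ as in Proposition~\ref{prop:calculus}\eqref{it:sample}, formula \eqref{eq:V} gives
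$$W^*\Sigma\Gamma W\ket p=\sum_{\xi:\,(p,\xi)\text{ admissible}}\sqrt{\rho(\bar\xi\,|\,p')}\;\Gamma(p,\xi)\sqrt{\rho(\xi\,|\,p)}\;\ket{p'}=\frac\theta\kappa DVD\ket p.$$
The claim follows from Proposition~\ref{prop:calculus}\eqref{it:algebra}--\eqref{it:sample}.
\end{proof}

\begin{remark}[Parameters in superposition]\label{r:control}
Suppose that $f$, $\rho$ and $\Phi$ also depend on an integer of $\poly(\ell)$ bits, and are cheap as functions of all their arguments. The circuits in Theorem~\ref{th:fb}\eqref{it:encode} and Lemma~\ref{l:schur} can read this integer from an additional register. For a common $\kappa$, they then encode the direct sum over its values with the same bounds.
\end{remark}

\section{Forward-backward simulation}\label{s:fb}
Our aim in this section is to implement $e^{-itH}$ on all of $\Hilbert$. We obtain a short time step from the resolvents
\begin{equation}\label{eq:Romega}
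\bigl(\Id+i(\theta H-\omega)\bigr)^{-1}=J_{\theta(A_\omega+B)},\qquad A_\omega:=i\Bigl(T-\frac\omega\theta\Bigr),\quad B:=iV,\quad\omega\in\R.
\end{equation}
Both operators are skew-adjoint, hence monotone. Let $D_\omega$, $\Phi_\omega$ and $K_\omega$ be given by \eqref{eq:DK} with $A=A_\omega$. The diagonal entries of $D_\omega^2$ are
$$f_\omega(p):=\bigl(1+(\theta E(p)-\omega)^2\bigr)^{-1/2}.$$
The following estimate is the central step. Its normalisation does not depend on $\omega$, and depends on $N$ only through $b=O(\log N)$.

\begin{lemma}[Uniform encoding]\label{l:uniform}
Let $\theta\in{]0,1]}$ and $\omega$ be rationals of $\poly(\ell)$ bits. Then $K_\omega$ has a $(\kappa,Q)$-encoding with
$$\kappa:=256\,b^2\eta Q\sqrt\theta.$$
\end{lemma}
\begin{proof}
Write $\nu=(\nu_1,\nu_\perp)$ with $\nu_\perp\in\Z^2$. Fix $p$, indices $k<j$, and $\nu_\perp$. As a function of $\nu_1$,
$$\theta E(p\oplus\xi)-\omega=a(\nu_1-u)^2+w$$
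for some $u,w\in\R$, where $a=2\pi^2\theta/L^2$ if $k=0$ and $a=4\pi^2\theta/L^2$ otherwise. In both cases $a\geq\theta/L^2$. Set $r_\pm:=u\pm\sqrt{\max\{0,-w/a\}}$. Whatever the sign of $w$, we have
$$|a(\nu_1-u)^2+w|\geq a\,|\nu_1-r_-|\,|\nu_1-r_+|\geq as^2,\qquad s:=\min_\pm|\nu_1-r_\pm|.$$
For an admissible pair with $p'=p\oplus\xi$, it follows that
\begin{equation}\label{eq:flower}
1/f_\omega(p')\geq\max\{1,as^2\}\geq\max\{1,\sqrt a\,s\}.
\end{equation}

Compute $r_\pm$ with error at most $\frac12$ by a fixed deterministic routine, project the results onto $[-2n,2n]$, and round them to integers $m_\pm$. These are cheap functions of $(\omega,p,j,k,\nu_\perp)$. Since $|\nu_1|<2n$ for an admissible pair, we have $\jb{\nu_1-m_\pm}\leq1+|\nu_1-r_\pm|$. Together with \eqref{eq:flower}, this yields
\begin{equation}\label{eq:resonance}
\min_\pm\jb{\nu_1-m_\pm}\leq1+s\leq\frac{1+L/\sqrt\theta}{f_\omega(p')}.
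\end{equation}

Put $m_\pm:=0$ when $k\geq j$, and define
$$\rho(\xi\,|\,p):=\frac1\eta\cdot\frac{z_k}Q\cdot\lambda_2(\nu_\perp)\cdot\frac{\lambda_1(\nu_1-m_-)+\lambda_1(\nu_1-m_+)}2.$$
This is a probability distribution on moves. By Example~\ref{ex:dyadic}, it is cheap when the registers are ordered as $j,k,\nu_\perp,\nu_1$. For an admissible pair, $|\nu_\perp|_\infty$ and $|\nu_1-m_\pm|$ are less than $2^b=8n$, so \eqref{eq:dyadic} gives
$$\rho(\xi\,|\,p)\geq\frac{z_k}{128\,b^2\eta Q\,\jb{\nu_\perp}^2\min_\pm\jb{\nu_1-m_\pm}}.$$
Using \eqref{eq:coeff}, \eqref{eq:resonance} and $\jb\nu\geq\jb{\nu_\perp}$, we deduce
$$\theta|c_k(\nu)|f_\omega(p')\leq\frac{z_k\,(\theta/L+\sqrt\theta)}{\jb{\nu_\perp}^2\min_\pm\jb{\nu_1-m_\pm}}\leq\kappa\,\rho(\xi\,|\,p),$$
where the last step uses $\theta/L\leq\sqrt\theta$. The same inequality for the admissible pair $(p',\bar\xi)$ reads $\theta|c_k(\nu)|f_\omega(p)\leq\kappa\,\rho(\bar\xi\,|\,p')$. The product of the two is \eqref{eq:schur}. As $K_\omega=i\theta D_\omega VD_\omega$, Lemma~\ref{l:schur} completes the proof.
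\end{proof}

\begin{remark}
The sum of $|\nu|^{-2}$ over a three-dimensional box of side $n$ is of order $n$, whereas over a two-dimensional box it is of order $\log n$. Once two components of a momentum transfer are fixed, approximate conservation of energy confines the third to the vicinity of two points. The weights supplied by the strengthening thus remove one dimension from the sum in Example~\ref{ex:hydrogen}. Locating the two points only requires solving a quadratic equation, which is why the gain can be realised by a circuit.
\end{remark}

To pass from resolvents to the exponential we use a crude quadrature rule. Only the logarithm of the number of nodes will affect the cost.

\begin{lemma}[Quadrature]\label{l:quadrature}
Let $\Omega$ be a positive integer and set $\omega_m:=m/\Omega^2$. For every real $x$ with $|x|\leq\Omega/2$,
$$\Biggl|e^{-ix}-\frac{e}{2\pi\Omega^2}\sum_{m=-\Omega^3}^{\Omega^3-1}\frac{e^{-i\omega_m}}{1+i(x-\omega_m)}\Biggr|\leq\frac7\Omega.$$
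\end{lemma}
\begin{proof}
Let $\varphi(\omega):=(1+i(x-\omega))^{-1}=\int_0^\infty e^{-(1+ix)s}e^{i\omega s}\,ds$. Fourier inversion at $s=1$ gives the improper integral $\int_\R e^{-i\omega}\varphi(\omega)\,d\omega=2\pi e^{-1-ix}$. For $|\omega|\geq\Omega$ we have $|\varphi(\omega)|\leq2/|\omega|$ and $|\varphi'(\omega)|\leq4/\omega^2$. Integration by parts then bounds each of the two tails by $6/\Omega$. The integrand is $2$-Lipschitz, so its Riemann sum on $[-\Omega,\Omega]$ with mesh $\Omega^{-2}$ has error at most $2/\Omega$. Finally, $14e/(2\pi)<7$.
\end{proof}

\begin{theorem}[Simulation of arbitrary states]\label{th:main}
Let $t>0$ and $\eps\in{]0,1[}$. Then $e^{-itH}$ can be implemented with error $\eps$ on $\Hilbert$ by a circuit on $\tO(Q)$ qubits with
$$\tO\bigl(Q+\eta^2Q^3t\bigr)$$
gates. For a neutral system, this is $\tO(\eta+\eta^5t)$.
\end{theorem}
\begin{proof}
Set $r:=\lceil(512\,b^2\eta Q)^2t\rceil$ and $\theta:=t/r$, so that $\theta\leq1$ and $\kappa\leq\frac12$ in Lemma~\ref{l:uniform}. It suffices to implement $e^{-i\theta H}$ with error $\eps/r$ using $\tO(Q)$ gates. Indeed, this circuit can then be applied $r$ times with the same ancillas, and the errors add.

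We have the crude bounds $\|T\|\leq60\eta n^2$ and $\|V\|\leq64\eta Qn^3$. Hence there is a power of two $\Omega$ with $\log\Omega=\poly(\ell)$ such that
$$\Omega\geq2(\|T\|+\|V\|)\qquad\text{and}\qquad C\sqrt{7/\Omega}\leq\eps/r,$$
where $C$ is the constant in Proposition~\ref{prop:calculus}\eqref{it:amplify}. Let $I:=\{-\Omega^3,\dots,\Omega^3-1\}$, and abbreviate the subscript $\omega_m$ to $m$. By Lemma~\ref{l:quadrature}, the spectral theorem, \eqref{eq:Romega} and Theorem~\ref{th:fb}\eqref{it:factor}, the operator
$$Y:=\frac e{2\pi\Omega^2}\sum_{m\in I}e^{-i\omega_m}D_m(\Phi_m+K_m)^{-1}D_m$$
satisfies $\|Y-e^{-i\theta H}\|\leq7/\Omega$.

To encode $Y$, add a register holding an integer $m\in{[-8\Omega^3,8\Omega^3[}$. By Lemma~\ref{l:uniform}, Theorem~\ref{th:fb}\eqref{it:encode} and Remark~\ref{r:control}, the operator
$$X:=\sum_me^{-i\omega_m}(\Phi_m+K_m)^{-1}\otimes\ket m\bra m$$
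has a $(2,Q)$-encoding. Let $m(p)$ be a cheap integer within distance $1$ of $\Omega^2\theta E(p)$. Set $b':=\log_2(4\Omega^3)$ and
$$\rho'(m\,|\,p):=\lambda_1^{b'}\bigl(m-m(p)\bigr).$$
This family is cheap. Since $|m(p)|\leq\Omega^3/2+1$, it is supported in the range of the register, and $|m-m(p)|<2^{b'}$ for $m\in I$. Furthermore,
$$\jb{m-m(p)}\leq1+\Omega^2|\omega_m-\theta E(p)|\leq2\Omega^2/f_m(p).$$
By \eqref{eq:dyadic}, it follows that $f_m(p)\leq8b'\Omega^2\rho'(m\,|\,p)$ for $m\in I$. The diagonal operator $\Gamma$ with entries
$$\Gamma(p,m):=\sqrt{\frac{f_m(p)}{8b'\Omega^2\rho'(m\,|\,p)}}\quad(m\in I),\qquad\Gamma(p,m):=0\quad(m\notin I),$$
therefore has a $(1,Q)$-encoding. If $W$ is the isometry associated with $\rho'$, then
$$\Gamma W\psi=\frac1{\sqrt{8b'}\,\Omega}\sum_{m\in I}D_m\psi\otimes\ket m,\qquad\text{and so}\qquad Y=\frac{8b'e}{2\pi}\,W^*\Gamma X\Gamma W.$$
By Proposition~\ref{prop:calculus}\eqref{it:algebra} and \eqref{it:sample}, and since $e<\pi$, the operator $Y$ has an $(8b',Q)$-encoding. As $b'=\poly(\ell)$, Proposition~\ref{prop:calculus}\eqref{it:amplify} implements $e^{-i\theta H}$ with error $C\sqrt{7/\Omega}\leq\eps/r$ using $\tO(Q)$ gates.
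\end{proof}

\begin{remark}
Apart from self-adjointness of $V$, the proof only uses that the coefficients $c_k(\nu)$ are cheap and satisfy \eqref{eq:coeff}. It therefore applies equally to screened (Yukawa) interactions, uniformly in the screening length.
\end{remark}

\section{Resolvents at low energy}\label{s:low}
We next implement $e^{-itH}$ on a low-energy spectral subspace, where a single self-adjoint resolvent is enough. The freedom in \eqref{eq:share} is used twice. We share the identity between two parts of the Hamiltonian to obtain a lower bound, and among the electrons to obtain an encoding.

\begin{assumption}\label{a:1}
The numbers $\mu\in\R$ and $\Lambda\geq\eta$ are such that $\frac12T+V+\mu\Id$ is $(-\frac\Lambda2)$-monotone.
\end{assumption}

\begin{remark}\label{r:always}
Assumption~\ref{a:1} can be met for every system. By \eqref{eq:hardy}, each unit vector $u\in\Hilbert$ satisfies
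$$|\langle u,Vu\rangle|\leq CQ\sum_{j=1}^\eta(1+\|\nabla_ju\|)\leq CQ\bigl(\eta+\sqrt\eta\,\|\nabla u\|\bigr)\leq\tfrac14\|\nabla u\|^2+C\eta Q^2.$$
One may therefore take $\mu=0$ and $\Lambda=C\eta Q^2$. A much smaller value is obtained for extended systems in Section~\ref{s:extended}.
\end{remark}

Throughout this section $\theta:=1/\Lambda$, and we use \eqref{eq:DK} with $A:=T$ and $B:=V+\mu\Id$. Then $\Phi=\Id$, and the diagonal entries of $D^2$ are $f(p):=(1+\theta E(p))^{-1}$.

\begin{lemma}[Sharing the identity among the electrons]\label{l:particles}
If $\Lambda\geq\eta$, then $\theta DVD$ has a $(\kappa,Q)$-encoding with $\kappa:=256\,bQ\sqrt{\eta\theta}$.
\end{lemma}
\begin{proof}
Let $T_j$ be the kinetic energy of electron $j$. By \eqref{eq:share}, $T^{(\theta,1)}=\sum_jT_j^{(\theta,1/\eta)}$. The entries $w_j(p):=\theta E_j(p)+1/\eta$ of these strengthenings thus satisfy $\sum_jw_j(p)f(p)=1$. Moreover,
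\begin{equation}\label{eq:wj}
w_j(p)\geq\sqrt{\frac\theta\eta}\,\frac{\jb{p_j}}L.
\end{equation}
For $p_j\neq0$ this follows from the arithmetic-geometric mean inequality, and for $p_j=0$ from $\theta\leq1/\eta$ and $L\geq1$. Define
$$\rho(\xi\,|\,p):=w_j(p)f(p)\cdot\frac{z_k}Q\cdot\frac{\lambda_3(\nu)+\lambda_3(p_j+\nu)}2.$$
This is a distribution on moves. It is cheap, because partial sums of the $w_j(p)$ take $O(\eta)$ arithmetic operations.

Let $(p,\xi)$ be admissible, $p':=p\oplus\xi$, $u:=p_j$ and $u':=p_j+\nu$. We claim that
\begin{equation}\label{eq:triangle}
\jb u\bigl(\jb\nu^{-3}+\jb u^{-3}\bigr)\cdot\jb{u'}\bigl(\jb\nu^{-3}+\jb{u'}^{-3}\bigr)\geq\jb\nu^{-4}.
\end{equation}
Indeed, for any $s>0$ we have $s\jb\nu^{-3}+s^{-2}\geq\jb\nu^{-2}$, by the first term if $s\geq\jb\nu$ and by the second otherwise. Now \eqref{eq:dyadic}, \eqref{eq:wj} and \eqref{eq:triangle} give
\begin{align*}
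\rho(\xi\,|\,p)\rho(\bar\xi\,|\,p')
&\geq f(p)f(p')\,w_j(p)w_j(p')\Bigl(\frac{z_k}{128\,bQ}\Bigr)^2\bigl(\jb\nu^{-3}+\jb{u'}^{-3}\bigr)\bigl(\jb\nu^{-3}+\jb u^{-3}\bigr)\\
&\geq f(p)f(p')\,\frac\theta\eta\Bigl(\frac{z_k}{128\,bQL\jb\nu^2}\Bigr)^2.
\end{align*}
By \eqref{eq:coeff}, this implies \eqref{eq:schur}, and Lemma~\ref{l:schur} applies.
\end{proof}

The operator $K$ need not be a contraction now. However, monotonicity makes $\Id+K$ uniformly positive, which allows us to replace the iteration \eqref{eq:fb} by an inversion polynomial.

\begin{theorem}[Simulation at low energy]\label{th:low}
Suppose that Assumption~\ref{a:1} holds, and let $\mathcal L$ be the span of the eigenvectors of $H+\mu\Id$ with eigenvalue at most $\Lambda$. Let $t>0$ and $\eps\in{]0,1[}$. Then $e^{-itH}$ can be implemented with error $\eps$ on $\mathcal L$ using
$$\tO\Bigl(Q\bigl(t+\Lambda^{-1}\bigr)\bigl(\Lambda+|\mu|+Q\sqrt{\eta\Lambda}\bigr)\Bigr)$$
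gates.
\end{theorem}
\begin{proof}
By \eqref{eq:share},
$$\Id+\theta(H+\mu\Id)=\bigl(\tfrac12T\bigr)^{(\theta,1/2)}+\bigl(\tfrac12T+V+\mu\Id\bigr)^{(\theta,1/2)}.$$
The first strengthening equals $\frac12D^{-2}$, and the second is monotone by Assumption~\ref{a:1}. Multiplying by $D$ on both sides gives $\Id+K\geq\frac12\Id$.

By Lemma~\ref{l:particles} and Proposition~\ref{prop:calculus}\eqref{it:algebra}--\eqref{it:diag}, the operator $\Id+K=\Id+\theta DVD+\theta\mu D^2$ has a $(\kappa',Q)$-encoding with
$$\kappa':=1+256\,bQ\sqrt{\eta/\Lambda}+|\mu|/\Lambda.$$
Proposition~\ref{prop:calculus}\eqref{it:invert} and Theorem~\ref{th:fb}\eqref{it:factor} then provide an $(8,\kappa'Q)$-encoding of
$$J:=J_{\theta(H+\mu\Id)}=D(\Id+K)^{-1}D.$$

This operator is self-adjoint and leaves $\mathcal L$ invariant, and its eigenvalues on $\mathcal L$ lie in $[\frac12,2]$. Apply Proposition~\ref{prop:calculus}\eqref{it:invert} again, now to $J$ and with $\delta:=\eps/(2+2\Lambda t)$. We obtain a real polynomial $P$ such that $P(J)$ has an $(8,\kappa'Q)$-encoding and differs from $J^{-1}$ by at most $\delta$ on $\mathcal L$. Since $\Lambda J^{-1}=H+(\Lambda+\mu)\Id$, it follows that
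$$\bigl\|e^{it(\Lambda+\mu)}e^{-it\Lambda P(J)}\psi-e^{-itH}\psi\bigr\|\leq\Lambda t\delta\|\psi\|\leq\frac\eps2\|\psi\|\quad\forall\psi\in\mathcal L.$$
By Proposition~\ref{prop:calculus}\eqref{it:simulate}, $e^{-it\Lambda P(J)}$ can be implemented with error $\eps/2$ using $\tO((1+\Lambda t)\kappa'Q)$ gates, which is the stated bound.
\end{proof}

\begin{remark}
With the parameters of Remark~\ref{r:always}, the gate count is $\tO(Q+\eta Q^3t)$. This saves a factor $\eta$ in the leading term of Theorem~\ref{th:main}, with no condition on the nuclei. The subspace $\mathcal L$ then contains every eigenvector of $H$ with nonpositive eigenvalue.
\end{remark}

\section{Applications}\label{s:applications}
We first use Theorem~\ref{th:main} to remove the discretisation altogether, and then apply Theorem~\ref{th:low} to systems with many nuclei.

\subsection{The Molecular Schr\"odinger Equation}
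On $L^2(\R^{3\eta})$, consider
$$\mathbf H:=-\tfrac12\Delta+\mathbf V,\qquad\mathbf V:=\sum_{1\leq k<j\leq\eta}\frac1{|x_j-x_k|}-\sum_{j,l}\frac{Z_l}{|x_j-R_l|}.$$
This operator is self-adjoint on $H^2(\R^{3\eta})$ \cite{Kato51}. We use the norms $\|u\|_{H^s}:=\|(\Id-\Delta)^{s/2}u\|$. Extending functions on $[-L/2,L/2]^{3\eta}$ by zero, we regard $\Hilbert$ as a subspace of $L^2(\R^{3\eta})$, with orthogonal projector $\Pi$. Fix a smooth function $\chi_0\colon\R\to[0,1]$ that equals $1$ on ${]-\infty,\frac18]}$ and $0$ on ${[\frac14,\infty[}$, and set $\chi(x):=\chi_0(|x|/L)$.

\begin{corollary}[Continuum dynamics]\label{cor:continuum}
Let $t>0$, $\eps\in{]0,1[}$ and $S\geq\max\{1,|R_1|,\dots,|R_M|\}$. There are $L$ and $n$, bounded by a polynomial in $Q$, $S$, $t$ and $1/\eps$, such that every unit vector $\psi_0$ with $\|\psi_0\|_{H^2}+\||x|\psi_0\|\leq S$ satisfies
\begin{equation}\label{eq:continuum}
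\bigl\|e^{-isH}\Pi\chi\psi_0-e^{-is\mathbf H}\psi_0\bigr\|\leq\eps\quad\forall s\in[0,t].
\end{equation}
Consequently, a circuit with $\tO(Q+\eta^2Q^3t)$ gates maps $\Pi\chi\psi_0$ to within $2\eps$ of $e^{-it\mathbf H}\psi_0$. The dependence of this gate count on $S$ and $1/\eps$ is polylogarithmic.
\end{corollary}
\begin{proof}
Let $\psi(s):=e^{-is\mathbf H}\psi_0$. Hardy's inequality gives
$$\|\mathbf Vu\|\leq2\eta Q\|\nabla u\|\leq\tfrac14\|\Delta u\|+4\eta^2Q^2\|u\|.$$
Since $\|\mathbf H\psi(s)\|$ is constant, we obtain $\|\psi(s)\|_{H^2}\leq C(S+\eta^2Q^2)$ for all $s$. For $w(x):=\min\{|x|,R\}$, integration by parts yields $\frac d{ds}\|w\psi\|^2\leq2\|w\psi\|\,\|\nabla\psi\|$. Integrating and letting $R\to\infty$, we conclude that
$$\|\psi(s)\|_{H^2}+\||x|\psi(s)\|\leq S':=C(1+t)(S+\eta^2Q^2)\quad\forall s\in[0,t].$$

Let $L\geq4S$ and $\phi:=\chi\psi$, which we also regard as a function on the torus. Since $|\nabla\chi|\leq C/L$ and $|\Delta\chi|\leq C\eta/L^2$, we have $\|\phi\|_{H^2}\leq C\eta S'$. The moment bound gives $\|\phi-\psi\|\leq8S'/L$. Furthermore,
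$$i\partial_s\phi=\bigl(-\tfrac12\Delta+\mathbf V_L\bigr)\phi+F,\qquad F:=\nabla\chi\cdot\nabla\psi+\tfrac12(\Delta\chi)\psi+(\mathbf V-\mathbf V_L)\phi.$$
On the support of $\chi$, all the distances $|x_j-x_k|$ and $|x_j-R_l|$ are at most $L/2$. Hence \eqref{eq:ewald} gives $\|F\|\leq C\eta QS'/L$.

Every plane wave outside $\Pset$ has $|p|\geq n$, so $\|(\Id-\Pi)\phi\|_{H^1}\leq(L/n)\|\phi\|_{H^2}$ on the torus. Also, $\|\mathbf V_Lu\|\leq C\eta Q\|u\|_{H^1}$ by \eqref{eq:hardy}. Applying $\Pi$ to the equation for $\phi$ gives
$$i\partial_s\Pi\phi=H\Pi\phi+\Pi\mathbf V_L(\Id-\Pi)\phi+\Pi F.$$
By Duhamel's formula and the bounds on $\|(\Id-\Pi)\phi\|$ and $\|\phi-\psi\|$, the left-hand side of \eqref{eq:continuum} is at most
$$C(1+t)\,\eta^2QS'\Bigl(\frac1L+\frac Ln\Bigr).$$
Take $n:=L^2$, with $L$ the least power of two for which $L\geq4S$ and this expression is at most $\eps$. This proves \eqref{eq:continuum}. The remaining claims follow from Theorem~\ref{th:main}.
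\end{proof}

\subsection{Extended Systems}\label{s:extended}
Fix constants $\bar z\geq1$, $r_0\in{]0,1]}$ and $c\geq1$. We call a system \emph{regular} if it is neutral, $Z_l\leq\bar z$ for all $l$, and distinct nuclei are at distance at least $r_0$ on the torus. In the rest of the paper, constants may depend on $\bar z$, $r_0$ and $c$. The total energy is $H+E_{\rm nuc}\Id$, where
$$E_{\rm nuc}:=\sum_{l<l'}Z_lZ_{l'}\,v_L(R_l-R_{l'}).$$
Let $\mathcal L_c$ be the span of its eigenvectors with eigenvalue at most $c\eta$.

\begin{corollary}[Bounded energy per particle]\label{cor:extended}
For a regular system, $e^{-itH}$ can be implemented with error $\eps$ on $\mathcal L_c$ using $\tO(\eta^2+\eta^3t)$ gates.
\end{corollary}
\begin{proof}
Choose an integer $\mu\in[E_{\rm nuc},E_{\rm nuc}+2]$. By Proposition~\ref{prop:stability} in Appendix~\ref{s:appendix}, we have $|\mu|=O(\eta^2)$, and Assumption~\ref{a:1} holds for an integer $\Lambda=O(\eta)$ with $\Lambda\geq(c+2)\eta$. Then $\mathcal L_c\subseteq\mathcal L$, and Theorem~\ref{th:low} applies with $Q=2\eta$.
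\end{proof}

\subsection{Eigenvalue Estimation}
The algorithms of \cite{BBMN,Su} estimate an eigenvalue of $H$ to accuracy $\eps$ with $\tO(\eta^3/(h\eps))$ gates, given the eigenvector. At bounded energy per particle, the factor $1/h$ can be dropped.

\begin{corollary}[Eigenvalues]
Consider a regular system, and let $\eps\in{]0,1[}$. Given one copy of a unit eigenvector $\psi\in\mathcal L_c$ of $H$, its eigenvalue can be estimated to within $\eps$, with probability at least $2/3$, using $\tO(\eta^3/\eps)$ gates.
\end{corollary}
\begin{proof}
Take $\mu$ and $\Lambda$ as in the previous proof. The eigenvalues of $(H+\mu\Id)/\Lambda$ on $\mathcal L_c$ lie in $[-\frac12,1]$, so they are determined by the eigenphases of $W:=e^{-i(H+\mu\Id)/\Lambda}$. Phase estimation \cite[Section~5.2]{NC} finds the eigenphase to within $\eps/\Lambda$ with probability at least $5/6$. It uses one controlled application of $W^{2^s}$ for each $2^s\leq C\Lambda/\eps$, and $\tO(1)$ further gates. In the exact procedure, the system register remains in the state $\psi$. We may therefore replace each application by the controlled circuit of Corollary~\ref{cor:extended}, with errors summing to at most $1/12$. The total evolution time is $O(1/\eps)$, which gives the bound.
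\end{proof}

\appendix
\section{Proof of the Energy Bound for Regular Systems}\label{s:appendix}
We prove here the estimate used in Corollary~\ref{cor:extended}. The argument is classical in the theory of stability of matter, where the use of positive definiteness goes back to Onsager (see \cite{LS}). We include it to cover the periodic setting. The exclusion principle is not needed, because the nuclei are separated.

\begin{proposition}[Extensive lower bound]\label{prop:stability}
For a regular system, $|E_{\rm nuc}|\leq C\eta^2$ and $\frac12T+V+E_{\rm nuc}\Id\geq-C\eta\Id$, where $C$ depends only on $\bar z$ and $r_0$.
\end{proposition}
\begin{proof}
The first bound follows from \eqref{eq:ewald} and the separation of the nuclei. For the second, consider the periodic Yukawa kernel
$$y(x):=\sum_{m\in\Z^3}\frac{e^{-|x+Lm|}}{|x+Lm|}\geq0.$$
Its Fourier coefficients are $4\pi L^{-3}(1+4\pi^2|\nu|^2/L^2)^{-1}$. Therefore $v_L=y+w-4\pi/L^3$, where
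$$w(x):=\frac1{\pi L}\sum_{\nu\neq0}\frac{e^{2\pi i\nu\cdot x/L}}{|\nu|^2(1+4\pi^2|\nu|^2/L^2)}.$$
The function $w$ is continuous and positive definite. There are at most $26s^2$ lattice points with $|\nu|_\infty=s\geq1$, so
$$w(0)\leq\frac{26}{\pi L}\int_0^\infty\frac{ds}{1+4\pi^2s^2/L^2}<3.$$

List the electrons and nuclei together, with positions $X_a$ and charges $q_a$. Then $\sum_aq_a=0$, $\sum_aq_a^2\leq(1+\bar z)\eta$ and
$$\mathbf V_L+E_{\rm nuc}=\sum_{a<a'}q_aq_{a'}\,v_L(X_a-X_{a'}).$$
By positive definiteness, $w$ contributes at least $-\frac12w(0)\sum_aq_a^2$ to this sum. By neutrality, the constant $-4\pi/L^3$ contributes $2\pi L^{-3}\sum_aq_a^2\geq0$. Dropping the repulsive Yukawa terms leaves
\begin{equation}\label{eq:onsager}
\mathbf V_L+E_{\rm nuc}\geq-C\eta-\sum_{j=1}^\eta U(x_j),\qquad U(x):=\sum_lZ_l\,y(x-R_l).
\end{equation}

The nuclei and their periodic images form an $r_0$-separated subset of $\R^3$. Choose smooth cutoffs $0\leq\chi_l\leq1$ on the torus, supported in the disjoint open balls of radius $r_0/2$ about the $R_l$, equal to $1$ on the concentric balls of radius $r_0/4$, and with $|\nabla\chi_l|\leq C$. Separation and exponential decay give
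$$U(x)\leq C+\bar z\sum_l\frac{\chi_l(x)^2}{|x-R_l|},$$
with distances taken on the torus. By the Hardy and Cauchy--Schwarz inequalities,
\begin{align*}
\int U|u|^2&\leq C\|u\|^2+2\bar z\sum_l\|\chi_lu\|\,\|\nabla(\chi_lu)\|\\
&\leq C\|u\|^2+2\bar z\|u\|\,\|\nabla u\|\leq\tfrac14\|\nabla u\|^2+C\|u\|^2.
\end{align*}
Applying this in each variable $x_j$ and using \eqref{eq:onsager} gives $-\frac14\Delta+\mathbf V_L+E_{\rm nuc}\geq-C\eta$ as quadratic forms. Restricting to $\Hilbert$ proves the claim.
\end{proof}

\end{document}
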